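\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} (\emph{#2})}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jD}{\langle D\rangle}
\newcommand{\jx}{\langle \xi\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\G}{\mathsf G}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
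\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title[Local energy decay for Maxwell on perturbed black holes]{Local energy decay for Maxwell fields on non-stationary perturbations of black-hole backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $g$ be a Lorentzian metric on $[0,\infty)\times\Sigma$, where $\Sigma=\{x\in\R^3: r=|x|\ge r_0\}$, and let $F$ be a two-form with dual $F^\star$ and sources
\begin{equation}\label{maxwell}
\nabla^\beta F^\star_{\alpha\beta}=I_\alpha,\qquad \nabla^\beta F_{\alpha\beta}=J_\alpha .
\end{equation}
When $g$ is a stationary, spherically symmetric black hole, Sterbenz and Tataru \cite{ST} proved local energy decay for $F$ modulo its charges, with a logarithmic weight at the photon sphere. They announced an analog for all small, well localized perturbations of the metric. Metcalfe, Tataru and Tohaneanu \cite{MTT} expected the same for Kerr and its small perturbations. We determine when such estimates hold. Besides the charges, the only obstruction is the behavior of light rays near the trapped set, where a time dependent metric can amplify their frequency.

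\begin{deff}[Backgrounds]
A background is a metric $g_0$ of one of the following two types.
\begin{enumerate}[i)]
\item A spherically symmetric black hole as in \cite{ST}. Thus $g_0=\underline g_{ab}(r)dx^adx^b+r^2g_{\mathbb S^2}$ with $(x^0,x^1)=(t,r)$, the covector $dt$ is timelike, and $\partial_r^k(\underline g-\mathrm{diag}(-1,1))=O(r^{-1-k})$. The function $g_0^{rr}$ has positive derivative and vanishes at some $r_M>r_0$, and $r$ decreases to the future in $r<r_M$. The potential $V=-r^{-2}g_0(\partial_t,\partial_t)$ has exactly one critical point $r_{\mathcal T}$ in $r>r_M$, which is non-degenerate.
\item A Kerr metric with $|a|<M$ and $r_-<r_0<r_M=r_+$. We add functions of $r$ to the ingoing time and azimuth, so that $dt$ is timelike and the coordinates are Boyer--Lindquist for large $r$.
\end{enumerate}
\end{deff}

\begin{deff}[Perturbations]
Fix $0<\sigma\le1$ and an integer $N$. A smooth metric $g$ is an $\epsilon$-perturbation of $g_0$ if its Cartesian components obey
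\[
|\partial_t^j\partial_x^k(g-g_0)|\le\epsilon\, r^{-1-\sigma-k},\qquad j+k\le N .
\]
\end{deff}

No symmetry, field equation or decay in time is imposed on $g$.

\subsection{Statement of the main theorems}

Let $\chi_j(r)$, $j\ge0$, be a smooth dyadic partition of unity. On a time interval $[T_0,T]$ we set
\[
\|F\|_{LE}=\sup_j2^{-j/2}\|\chi_jF\|_{L^2L^2},\qquad
\|J\|_{LE^{*,\theta}}=\sum_j2^{j/2}\|\chi_jJ\|_{L^2H^\theta},\qquad LE^*=LE^{*,0}.
\]
Let $Q(t),Q^\star(t)$ be the fluxes of $F,F^\star$ through the sphere $r=r_0$. For free fields these are the conserved charges. Solutions are assumed smooth, with $F,\partial F\in L^\infty L^2$. We say that an estimate \emph{holds} if its constant is independent of $F$ and of $0\le T_0<T$.

Let $\mathcal T\subset\Sigma$ be the set swept out by the trapped null geodesics of $g_0$. Fix a compact shell $\cS=\{R_1\le r\le R_2\}$, $R_1>r_M$, with $\mathcal T$ in its interior. A \emph{ray segment} is a future directed null geodesic $\gamma$ of $g$, parametrized by $t\in[t_1,t_2]$, which stays in $\cS$. Its \emph{frequency} is $\omega(t)=dt/ds$, where $s$ is an affine parameter.

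The first theorem concerns the estimate
\begin{equation}\label{LEtheta}
\|F\|_{L^\infty L^2}+\|F\|_{LE}\lesssim\|F(T_0)\|_{H^\theta}+\|(I,J)\|_{LE^{*,\theta}}+\|(Q,Q^\star)\|_{L^2[T_0,T]}
\end{equation}
and the following bound for all ray segments:
\begin{equation}\label{raykappa}
\omega(t_2)\le Ae^{\kappa(t_2-t_1)}\omega(t_1).
\end{equation}

\begin{theorem}[Local energy decay for arbitrary small perturbations]\label{thmA}
There are $N,\epsilon_0,C_0$, depending only on $g_0,\sigma,\cS$, such that the following is true for every $\epsilon$-perturbation with $\epsilon\le\epsilon_0$. Let $0\le\theta\le\frac1{16}$.
\begin{enumerate}[a)]
\item If \eqref{raykappa} is valid for some $A$ and some $\kappa>0$, then \eqref{LEtheta} holds whenever $\theta\ge C_0\kappa$. One can always take $\kappa=C_0\epsilon$.
\item If \eqref{LEtheta} holds, then \eqref{raykappa} is valid for $\kappa=C_0\theta$ and some $A$.
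\end{enumerate}
\end{theorem}

The second theorem characterizes the estimates with no loss of derivatives. By a \emph{weight} we mean a measurable function $0\le w(t,x)\le1$, equal to $1$ outside $\cS$, such that $|w(t,x)-w(t,x')|\le\varsigma(|x-x'|)$ for a non-decreasing $\varsigma$ with $\int_0^1\varsigma(d)^2\,\frac{dd}{d}<\infty$.

\begin{theorem}[Lossless estimates]\label{thmB}
Let $g$ be as in Theorem \ref{thmA} and let $w$ be a weight. The estimate
\begin{equation}\label{LEw}
\|F\|_{L^\infty L^2}+\|wF\|_{LE}\lesssim\|F(T_0)\|_{L^2}+\|w^{-1}(I,J)\|_{LE^*}+\|(Q,Q^\star)\|_{L^2[T_0,T]}
\end{equation}
holds if and only if there is an $A$ such that all ray segments obey
\begin{equation}\label{rayw}
\omega(t_2)+\int_{t_1}^{t_2}w(t,\gamma(t))^2\,\omega(t)\,dt\le A\,\omega(t_1).
\end{equation}
\end{theorem}

The ray conditions are easy to check in the main cases.

\begin{corollary}\label{cor}
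Let $g$ be as in Theorem \ref{thmA}, and put $\ell(t)=\sup_{\cS}|\partial_tg(t,\cdot)|$.
\begin{enumerate}[a)]
\item If $\ell(t)\to0$, at any rate, then \eqref{LEtheta} holds for every $\theta>0$.
\item If $\ell\in L^1$, in particular if $g$ is stationary, then \eqref{LEw} holds for every weight which vanishes within distance $C_0\epsilon$ of $\mathcal T$.
\item Let $g=g_0$, and let $w=\mathsf w(\dist(x,\mathcal T))$ equal $1$ outside $\cS$, with $\mathsf w\ge0$ continuous and non-decreasing. Then \eqref{LEw} holds if and only if $\int_0^1\mathsf w(d)^2\,\frac{dd}{d}<\infty$.
\end{enumerate}
\end{corollary}

For comparison, let $\overline F$ be the spherically symmetric part of $F$, and let $w_{ln}=(1+|\ln|r-r_{\mathcal T}||)/(1+|\ln r|)$. The main theorem of \cite{ST} states that on a background of type i),
\begin{equation}\label{STest}
\|w_{ln}^{-1}(F-\overline F)\|_{LE}\lesssim\|F(T_0)\|_{L^2}+\|w_{ln}(I,J)\|_{LE^*}.
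\end{equation}
On such a background $F-\overline F$ has no charges, and its sources are $(I,J)$ minus their spherically symmetric parts. Hence Corollary \ref{cor}c) replaces $w_{ln}$ in \eqref{STest} by $w_{ln}^b$ for every $b>\frac12$, and shows that $b=\frac12$ is impossible. On the other hand, \eqref{STest} itself is not stable under perturbation.

\begin{theorem}[The loss occurs]\label{thmC}
For every background there is a $c>0$ with the following property. For all small $\epsilon$ there is an $\epsilon$-perturbation, equal to $g_0$ outside $\cS$, for which \eqref{LEtheta} fails when $\theta<c\epsilon$. On this metric, free chargeless fields obey no uniform energy bound. For backgrounds of type i) they also violate \eqref{STest}.
\end{theorem}

\subsection{Background and further remarks}

Free Maxwell fields were studied on Schwarzschild by Blue \cite{Bl}, and on slowly rotating Kerr by Andersson--Blue \cite{AB} and Ma \cite{Ma}. For $|a|<M$ the Teukolsky equation was treated by Shlapentokh-Rothman and Teixeira da Costa \cite{SRT} and by Millet \cite{Mi}. Benomio and Teixeira da Costa \cite{BT} proved boundedness and decay for the full source-free system on exact Kerr.

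On non-stationary perturbations of Kerr there are estimates for scalar waves by Lindblad--Tohaneanu \cite{LT} and Ma--Szeftel \cite{MS1}, and for the spin $\pm2$ Teukolsky system by Ma--Szeftel \cite{MS2}. There is also the microlocal theory of Hintz \cite{Hi1,Hi2} and Jia \cite{Ji}. In these works the metric converges to a stationary one near the trapped set. Some of them allow radiation at infinity, which we do not. We know of no earlier estimate of this type without such convergence, and of no earlier necessary and sufficient condition. We do not treat extremal black holes, nor the higher order estimates which \cite{MTT} also assumes, and the constant $C_0$ is not optimized.

The proof borrows several ideas.
\begin{itemize}
\item We combine a robust high frequency bound with a lossy bound on the background, as in \cite{MST,MS1,MS2}. The lossy bound comes from \eqref{STest} or, as in \cite{MS2}, from \cite{Mi}.
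\item At the horizon we use the red shift of \cite{DR}, in the microlocal form of \cite{Va}.
\item Commuting with a defining function of the unstable manifold is an idea of Dyatlov \cite{Dy2}; see also \cite{Hi1,HK}.
\item Interpolation at a trapped set and propagation for logarithmic times go back to \cite{Bu,NZ,WZ}. Logarithmic weights were introduced in \cite{MMTT}.
\item The necessity proofs use wave packets, as in \cite{Sb}.
\end{itemize}

\subsection{Organization of the paper}

Section \ref{s:red} reduces the positive results to a low frequency estimate and a high frequency estimate. The former is proved in Section \ref{s:low}. Section \ref{s:half} describes the null geodesic flow and converts \eqref{maxwell} into half-wave equations. Their evolution is unitary even when $g$ depends on time, which is the conservation of photon number. Sections \ref{s:away} and \ref{s:trap} prove the high frequency estimate, first away from the trapped set and then on it. Section \ref{s:nec} contains the converse statements and the proofs of Corollary \ref{cor} and Theorem \ref{thmC}.

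\subsection{Some notation}

We write $\|\cdot\|$ for the $L^2(\R^3)$ norm. Functions on $\Sigma$ are extended by zero. The metrics are extended smoothly to $\R^3$, keeping $dt$ timelike, $g_0$ stationary and $g-g_0=O(\epsilon)$.

$\Op$ is the Weyl quantization, and $S^{m,l}$ is the class of symbols with $|\partial_x^j\partial_\xi^ka|\lesssim\la x\ra^{l-j}\jx^{m-k}$ uniformly in $t$. Homogeneous symbols are tacitly cut off near $\xi=0$. We use the composition formula, the sharp G\aa rding inequality and Egorov's theorem \cite{Ho,Ta}. Each use involves finitely many symbol seminorms, and this determines $N$.

Throughout, $\mu(r)$ is a smooth function with
\begin{equation}\label{mu}
\mu\gtrsim\la r\ra^{-1-\sigma/2},\qquad|\partial_x^k\mu|\lesssim\la r\ra^{-k}\mu,\qquad\int_0^\infty\mu\,dr\lesssim1 .
\end{equation}
All constants are uniform in such $\mu$. For a Fourier multiplier $\varpi$ we set
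\[
\|u\|_\varpi=\|\mu^{1/2}\varpi(D)u\|_{L^2L^2},\qquad\|f\|^*_\varpi=\|\mu^{-1/2}\varpi(D)f\|_{L^2L^2},
\]
and we write the subscript $s$ when $\varpi=\jx^s$. A \emph{cutoff} $\zeta(r)$ is smooth and non-decreasing, vanishes near $r\le r_0$, and equals $1$ near $r\ge r_M$. We write $\zeta\prec\zeta'$ if $\zeta'=1$ near $\supp\zeta$.

\section{First Order Formulation. Reduction to Low and High Frequency Estimates}\label{s:red}

Write $g=-\alpha^2dt^2+\bar g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)$, and put $\G=\alpha\bar g/\sqrt{\det\bar g}$. The restriction of $F\pm iF^\star$ to a time slice has the form $\frac12\epsilon_{ijk}\Psi^idx^j\wedge dx^k$ with $\Psi\in\mathbb C^3$. Self-duality determines the remaining components. For the appropriate sign, \eqref{maxwell} becomes
\begin{equation}\label{sys}
\partial_t\Psi+\curl(\cM\Psi)=f,\qquad\dv\Psi=\rho,\qquad\cM\Psi=i\G\Psi+\beta\times\Psi,
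\end{equation}
with the Euclidean curl and divergence. The correspondences $F\leftrightarrow\Psi$ and $(I,J)\leftrightarrow(f,\rho)$ are pointwise linear isomorphisms with bounded derivatives. The flux $q$ of $\Psi$ through the inner boundary has modulus $|(Q,Q^\star)|$.

We have $\curl(\beta\times\Psi)=\beta\rho-\mathcal L_\beta\Psi$, where $\Psi$ is regarded as a vector density. Hence
\begin{equation}\label{symm}
(\partial_t+i\mathcal A-\tfrac12\mathsf K)\G^{1/2}\Psi=\G^{1/2}(f-\beta\rho),\qquad
\mathsf K=\G^{-1/2}\big((\partial_t-\mathcal L_\beta)\G\big)\G^{-1/2}=O(r^{-1-\sigma}).
\end{equation}
Here $\mathcal A$ is a symmetric differential operator with principal symbol $-\beta\cdot\xi+\G^{1/2}(i\xi\times)\G^{1/2}$. The formula for $\mathsf K$ is obtained by differentiating $\int\bar\Psi\G\Psi\,dx$. The eigenvalues of the symbol are $-\beta\cdot\xi$ and $-\beta\cdot\xi\pm\alpha|\xi|_{\bar g}$, so the system propagates inside the light cone.

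We measure the data by
\[
\cN_\theta=\|\Psi(T_0)\|_{H^\theta}+\|(f,\rho)\|^*_\theta+\|q\|_{L^2},\qquad
\cN_w=\|\Psi(T_0)\|+\|w^{-1}(f,\rho)\|^*_0+\|q\|_{L^2}.
\]
Both quantities control $\cN_0$.

\begin{lemma}[Energy estimates]\label{l:energy}
For a cutoff $\zeta$ and $s\in\{0,-\frac18\}$,
\begin{equation}\label{fill}
\|(1-\zeta)\Psi\|_s\lesssim\cN_0+\|(\partial_r\zeta)\Psi\|_s .
\end{equation}
If $\chi(r)$ is smooth, vanishes on $\cS$, and equals $1$ outside a compact subset of $\{r>r_M\}$, then
\begin{equation}\label{energy}
\|\chi\Psi\|_{L^\infty L^2}\lesssim\cN_0+\|1_{\Sigma\setminus\cS}\Psi\|_0 .
\end{equation}
\end{lemma}

\begin{proof}
On $\Sigma\cap\supp(1-\zeta)$, future causal curves have $\dot r\le-c$. So the value of $(1-\zeta)\Psi$ at time $t$ depends only on its sources in a time interval $[t-C,t]$, and on the data if $t\le T_0+C$. Extend these by zero, apply the $H^s$ estimate for \eqref{symm} on $\R^3$ over that interval, and integrate in $t$. This gives \eqref{fill}. The bound \eqref{energy} is the $L^2$ identity for \eqref{symm} applied to $\chi\Psi$, because $|\mathsf K|\lesssim\mu$ and the flux through $r=r_0$ has a favorable sign.
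\end{proof}

\begin{proposition}[Lossy estimate on the background]\label{p:low}
There is an integer $k_0\ge1$ with the following property. Let $r_0\le r_*<r_M$, let $\zeta$ be a cutoff supported in $r>r_*$, and let $\Psi$ solve \eqref{sys} for $g_0$ in $r\ge r_*$. Then, with the right side taken over $r\ge r_*$,
\begin{equation}\label{low}
\|\zeta\Psi\|_{-1/8}\lesssim\|\Psi(T_0)\|_{H^{k_0}}+\|(f,\rho)\|_{LE^{*,k_0}}+\|q\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proposition}[High frequency estimates]\label{p:high}
Let $\zeta\prec\zeta'$ be cutoffs, $s_0=k_0+1$, and $\epsilon$ small.
\begin{enumerate}[a)]
\item For $\Lambda\ge1$ and $-\frac18\le s\le s_0$ put $\varpi_s=\jx^s(1+\jx/\Lambda)^{-s-1/8}$. With $C$ independent of $\Lambda$,
\[
\|\zeta\Psi\|_{\varpi_s}\le C_\Lambda\cN_0+C\|\zeta'\Psi\|_{\varpi_s\jx^{-3/8}} .
\]
\item If \eqref{raykappa} is valid and $0<C_0\kappa\le\theta\le\frac1{16}$, then $\|\zeta\Psi\|_0\lesssim\cN_\theta+\|\Psi\|_{-1/8}$.
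\item If \eqref{rayw} is valid, then $\|w\zeta\Psi\|_0\lesssim\cN_w+\|\Psi\|_{-1/8}$, with a constant depending on $w$ only through $A$ and $\varsigma$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof that these imply \eqref{LEtheta} and \eqref{LEw}]\mbox{}

\step{1}{The lower order term} We claim that $\|\Psi\|_{-1/8}\lesssim\cN_0$. Since $\varpi_s\jx^{-3/8}\le\varpi_{s-3/8}$, finitely many applications of part a) with nested cutoffs give
\begin{equation}\label{iter}
\|\zeta\Psi\|_{\varpi_{s_0}}\le C_\Lambda\cN_0+C\|\Psi\|_{-1/8}.
\end{equation}
Let $\Pi$ be convolution with $\Lambda^3\varphi(\Lambda x)$, where $\varphi\in C_0^\infty$ and $\int\varphi=1$. Choose $r_*<r_M$ with $\zeta=1$ near $\{r\ge r_*\}$. For large $\Lambda$, the field $\Pi\zeta\Psi$ solves \eqref{sys} for $g_0$ in $r\ge r_*$, with sources $\Pi\zeta\rho$ and
\[
\Pi\zeta f+\curl[\cM_0,\Pi]\zeta\Psi-\curl\Pi(\cM-\cM_0)\zeta\Psi .
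\]
Its flux is an average of fluxes of $\Psi$ through translated spheres. By the divergence theorem it is $O(\cN_0)$ in $L^2_t$.

The symbol of $[\cM_0,\Pi]$ has size $\la x\ra^{-2}\Lambda^{-1}\la\xi/\Lambda\ra^{-K}$ for every $K$. So the second source is $O(\Lambda^{-1}\|\zeta\Psi\|_{\varpi_{s_0}})$ in the norm $\|\cdot\|^*_{k_0}$, which controls $LE^{*,k_0}$. The third source is $O(\epsilon\Lambda^{k_0+2}\|\Psi\|_{-1/8})$. We also have $\|(1-\Pi)\zeta\Psi\|_{-1/8}\lesssim\Lambda^{-1}\|\zeta\Psi\|_{\varpi_{s_0}}$. Now \eqref{low}, \eqref{iter} and \eqref{fill} yield
\[
\|\Psi\|_{-1/8}\le C_\Lambda\cN_0+C(\Lambda^{-1}+\epsilon\Lambda^{k_0+2})\|\Psi\|_{-1/8}.
\]
The claim follows by fixing $\Lambda$ large and then $\epsilon$ small.

\step{2}{Space-time and energy bounds} Parts b) and c), together with \eqref{fill} for $s=0$, now give $\|\Psi\|_0\lesssim\cN_\theta$ and $\|w\Psi\|_0\lesssim\cN_w$ respectively. In the second case we may replace $w$ by $1$ for $t\in[T-1,T]$, as this only changes $A$ by a bounded factor. In either case \eqref{energy} then bounds $\|\Psi(t')\|$ for some $t'\in[T-1,T]\cap[T_0,T]$. The local energy estimate for \eqref{symm} bounds $\|\Psi(T)\|$, and $T$ is arbitrary.

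\step{3}{Choice of $\mu$} Fix $j_0$. Let $a_j$ be the $j$-th summand in the dyadic norm of the sources, divided by that norm. Take
\[
\mu=\sum_jc_j2^{-j}\chi_j,\qquad c_j=\sum_i2^{-\sigma|i-j|/2}(a_i+\delta_{ij_0}+\delta_{i0}).
\]
Then \eqref{mu} holds, the starred norm of the sources is bounded by their dyadic norm, and $\mu\gtrsim2^{-j_0}$ on $\supp\chi_{j_0}$. Taking the supremum over $j_0$ finishes the proof.
\end{proof}

\section{The Lossy Estimate on the Background}\label{s:low}

Here we prove Proposition \ref{p:low}. We may take $T_0=0$.

\begin{proof}[Proof for backgrounds of type i)]
Apply \eqref{STest} in $r\ge r_*$. Multiplication by $w_{ln}$ is locally bounded from $H^{1/8}$ to $L^2$, and so from $L^2$ to $H^{-1/8}$. This gives \eqref{low} for $F-\overline F$ with $k_0=1$. The divergence theorem shows that
\[
r^2|\overline F(t,r)|\lesssim|q(t)|+\int_{r_*\le|x|\le r}|\rho|\,dx .
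\]
By Cauchy--Schwarz on dyadic shells, $\|\overline F\|_{LE}\lesssim\|q\|_{L^2}+\|\rho\|_{LE^*}$.
\end{proof}

For Kerr we use the following case of \cite[Theorem 1.1]{Mi}, which is proved there on the extension of the exterior past the event horizon. \emph{There is a $k$ such that, for every $R$, a solution $u$ of the spin $\pm1$ Teukolsky equation in $r>r_*$ with $H^k$ Cauchy data supported in $r\le R$ satisfies $|u|+|\partial_tu|\le C\la t\ra^{-3/2}$ in $r_*<r\le R$.} By the uniform boundedness principle, $C$ is at most a multiple of the norm of the data.

\begin{proof}[Proof for Kerr]\mbox{}

\step{1}{Free fields} We claim, after increasing $k$, that a free chargeless field with data supported in $r\le R'$ obeys
\begin{equation}\label{free}
\|\Psi(t)\|_{L^2(r_*<r<R')}\lesssim\la t\ra^{-3/2}\|\Psi(0)\|_{H^k}.
\end{equation}
The two extreme Newman--Penrose components solve the Teukolsky equation, so they and their time derivatives decay at this rate. Let $\phi_1$ be the middle component and $\vartheta$ the polar angle. The Maxwell equations express the whole differential of $(r-ia\cos\vartheta)^2\phi_1$ as a first order operator applied to the extreme components \cite{Ch,BT}. Ne\v cas' inequality $\inf_c\|u-c\|_{L^2}\lesssim\|\nabla u\|_{H^{-1}}$ then shows that $\Psi(t)$ is a multiple of the Coulomb field, up to an admissible error. The multiple is admissible too, because the flux of $\Psi$ through every sphere vanishes.

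\step{2}{The far region} Let $g^\infty$ equal $g_0$ for $r\ge R$ and the Minkowski metric $\mathbf m$ for $r\le R/2$. We arrange that $|g^\infty-\mathbf m|\lesssim(R+r)^{-1}$, with derivatives of size $(R+r)^{-2}$. For large $R$, solutions for $g^\infty$ on $\R^3$ obey
\begin{equation}\label{far}
\sum_{j\le n}\|\partial_x^j\Psi\|_{LE}\lesssim\|\Psi(0)\|_{H^n}+\|(f,\rho)\|_{LE^{*,n}},\qquad n\le k+1 .
\end{equation}
To see this, contract the energy momentum tensor $\mathbf T$ with $C\partial_t+b\,\partial_r$, where $b=r/(r+2^j)$. As $\mathbf T$ is trace free, the flat bulk term is
\[
b'\mathbf T_{00}+(b/r-b')(\mathbf T_{00}-\mathbf T_{rr})\ge b'\mathbf T_{00}.
\]
The metric errors total $O(R^{-1}\log R)\|\Psi\|_{LE}^2$, and are absorbed after taking the supremum over $j$. Commuting \eqref{sys} with $\partial_x$ produces errors which are smaller than the left side of \eqref{far} by a factor $O(R^{-1})$ in $LE^*$.

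\step{3}{Reduction to compactly supported sources} Let $\chi(r)$ vanish for $r\le R$ and equal $1$ for $r\ge2R$. Let $\mathfrak B$ be Bogovskii's operator on the ball $r<3R$ \cite{Ga}. It preserves compact support in the ball, is bounded on Sobolev spaces, and satisfies $\dv\mathfrak Bu=u-\varphi\int u$ for a fixed bump function $\varphi$.

Put $\mathcal Cf=\chi f-\mathfrak B(\nabla\chi\cdot f)$. Let $\Psi^\infty$ solve the first equation of \eqref{sys} for $g^\infty$, with source $\mathcal Cf$ and data $\mathcal C\Psi(0)$. Then
\[
\dv\Psi^\infty=\dv\mathcal C\Psi=\chi\rho+\varphi\int\nabla\chi\cdot\Psi\,dx ,
\]
because the first two expressions have the same initial value and the same time derivative. The last integral is an average of fluxes, so it is controlled by $q$ and $\rho$. Thus \eqref{far} bounds $\Psi^\infty$ by the right side of \eqref{low}, with $k_0=k+1$.

Let $\chi_1(r)$ vanish for $r\le3R$ and equal $1$ for $r\ge4R$. The field $\Psi'=\Psi-\chi_1\Psi^\infty$ has data and sources $(f',\rho')$ supported in $r\le4R$. It has zero flux through larger spheres. Set
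\[
\Psi''=\Psi'+\frac{x}{r^3}\int_r^\infty\rho'(t,sx/r)\,s^2ds .
\]
This field is divergence free and chargeless. Since $\partial_t\rho'=\dv f'$, its data and source are controlled in $H^k$ and $L^2H^k$. They are supported in $r\le4R$, and are themselves divergence free with zero flux. By Duhamel's formula, \eqref{free} and Young's inequality, $\Psi''$ is bounded in $L^2L^2(r\le5R)$. Finally, \eqref{far} with $n=0$ applied to $\chi_1\Psi''$ bounds it in $LE$.
\end{proof}

\section{The Null Geodesic Flow and the Half-Wave Equations}\label{s:half}

\subsection{Description of the geometry}

Put $p=-\beta\cdot\xi+\alpha|\xi|_{\bar g}$, and let $p_0$ be the same function for $g_0$. The Hamilton flow $\Phi_{t,s}$ of $p$ is the future null geodesic flow, parametrized by $t$. Along it we write $\dot m=\partial_tm+\{p,m\}$. We have $\alpha|\xi|_{\bar g}=\alpha^2dt/ds$, so from now on we may and do take $\omega=\alpha|\xi|_{\bar g}$. Conic sets are identified with subsets of the cosphere bundle.

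\begin{lemma}[The background flow]\label{l:flow}
The flow of $p_0$ has the following properties.
\begin{enumerate}[i)]
\item The orbits which stay over a compact subset of $\{r>r_M\}$ form a compact manifold $\Gamma$. On $\Gamma$ we have $p_0>0$, and the differential of the flow on $T\Gamma$ grows subexponentially. Near $\Gamma$ there are smooth functions $\phi_u,\phi_s$ of degree zero with
\[
\Gamma=\{\phi_u=\phi_s=0\},\quad\dot\phi_u=-c_u\phi_u,\quad\dot\phi_s=c_s\phi_s,\quad c_u,c_s>0,\quad\{\phi_u,\phi_s\}>0 .
\]
A point near $\Gamma$ converges to $\Gamma$ in the past if and only if $\phi_u=0$.
\item Let $\mathcal R=\{r=r_M,\ \xi\in\R_+dr\}$. Near $\mathcal R$ there are smooth homogeneous functions $\xi_r\approx|\xi|$ and $G\approx\dist(\cdot,\mathcal R)^2$ with $\dot\xi_r\le-c\,\xi_r$ and $\dot G\ge cG$.
\item In the past, every orbit from $r\ge r_0$ converges to $\Gamma$, converges to $\mathcal R$, or escapes to infinity with $\mathsf y:=x\cdot\xi/(|x||\xi|)\to-1$.
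\end{enumerate}
\end{lemma}

\begin{proof}
In ingoing null coordinates, a positive multiple of the dual metric is $\Delta\xi_r^2+2\Upsilon\xi_r+\mathsf C$. For type i), $\Delta=r^2g_0^{rr}$, $\Upsilon=r^2|\det\underline g|^{-1/2}\xi_t$, and $\mathsf C$ is the squared angular momentum. For Kerr,
\[
\Delta=r^2-2Mr+a^2,\qquad\Upsilon=(r^2+a^2)\xi_t+a\xi_\varphi,\qquad\mathsf C=\xi_\vartheta^2+(a\xi_t\sin\vartheta+\xi_\varphi/\sin\vartheta)^2 .
\]
The quantities $\xi_t,\xi_\varphi,\mathsf C$ are conserved. On the null cone, Hamilton's equations give
\begin{equation}\label{radial}
r'=2(\Delta\xi_r+\Upsilon),\qquad\xi_r'=-(\partial_r\Delta)\xi_r^2-2(\partial_r\Upsilon)\xi_r,\qquad(r')^2=4(\Upsilon^2-\Delta\mathsf C).
\end{equation}
As $\partial_r\Delta(r_M)>0$, part ii) follows with $G=(\xi_t^2+\xi_\varphi^2+\mathsf C)/\xi_r^2$.

In $r>r_M$, any critical point $\bar r$ of $\mathcal V=\Upsilon^2/\Delta$ with $\mathcal V(\bar r)>0$ is a non-degenerate minimum. For type i) this holds because $\mathcal V=\xi_t^2/V$. For Kerr, this fact and the normal hyperbolicity asserted in part i) are proved in \cite[Section 3.2]{Dy1}. In both cases one takes, up to sign,
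\[
\phi_{u},\phi_s=|\xi_t|^{-1}\Big(\Delta\xi_r+\Upsilon\mp\mathrm{sgn}(r-\bar r)\sqrt{\Delta(\mathcal V(r)-\mathcal V(\bar r))}\Big).
\]
For type i), part i) is read off from \eqref{radial} and the periodicity of the geodesic flow on $\mathbb S^2$.

Since $\mathcal V$ has no positive local maximum, $r$ cannot oscillate between two turning points. So $r$ is eventually monotone in the past. If it tends to infinity, then $\mathsf y\to-1$. Otherwise the limit set is invariant and $r$ is constant on it, with $r\ge r_M$. If $r>r_M$ it lies in $\Gamma$. If $r=r_M$ it has $\Upsilon=\mathsf C=0$, which forces $G=0$.
\end{proof}

Let $\cB_\delta=\{|\phi_u|,|\phi_s|\le\delta\}$. Fix $\delta_1,\nu>0$ so that $\cB_{\delta_1}$ lies over $\cS$, and so that $p_0>0$ and $c_u,c_s\ge\nu$ on it. By compactness, for small $\epsilon$ a ray segment of $g$ lies in $\cB_{\delta_1}$ except for a bounded time at each end. There the equations for $\phi_u,\phi_s$ hold up to $O(\epsilon)$. Integrating the first forward and the second backward gives
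\begin{equation}\label{shadow}
\dist(\gamma(t),\Gamma)\lesssim e^{-\nu(t-t_1)}+e^{-\nu(t_2-t)}+\epsilon .
\end{equation}
On $\cB_{\delta_1}$ we also have $p\approx\omega$ and $|\dot p|=|\partial_tp|\lesssim\ell(t)p$, with $\ell$ as in Corollary \ref{cor}. Hence
\begin{equation}\label{shift}
\big|\log\big(\omega(t_2)/\omega(t_1)\big)\big|\le C+C\int_{t_1}^{t_2}\ell(t)\,dt .
\end{equation}
In particular \eqref{raykappa} is valid with $\kappa=C\epsilon$.

The next lemma produces an unstable manifold for $g$. It requires no limit of $g$ as $t\to\infty$.

\begin{lemma}[An invariant hypersurface]\label{l:graph}
After shrinking $\delta_1$, and for small $\epsilon$, there is a function $\phi(t,x,\xi)$ of degree one on $[0,\infty)\times\cB_{\delta_1}$ with
\[
\phi=p_0(\phi_u+O(\epsilon)),\qquad\dot\phi=-(c_u+O(\epsilon))\phi
\]
along the flow of $g$. The error bounds hold in $C^{N-4}$, uniformly in $t$.
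\end{lemma}

\begin{proof}
Use product coordinates $(\phi_u,z)$, where $z$ ranges over $\Gamma_u=\{\phi_u=0,\ |\phi_s|\le\delta_1\}$ and $\phi_s$ depends only on $z$. The flow of $g$ reads
\[
\dot\phi_u=-c_u\phi_u+O(\epsilon),\qquad\dot z=Y(t,z,\phi_u)=Y_0(z)+O(|\phi_u|+\epsilon).
\]
The graph $\phi_u=\psi(t,z)$ is invariant provided that
\[
\partial_t\psi+Y(t,z,\psi)\psi=-c_u(z,\psi)\psi+O(\epsilon).
\]
We solve this equation with $\psi(0)=0$. The boundary of $\Gamma_u$ is outflowing, so no boundary condition is needed.

Over $\Gamma$, the backward flow of $Y_0$ grows subexponentially on $T\Gamma_u$, since it contracts the quotient by $T\Gamma$. Take any Riemannian metric $\mathsf g_0$ on $\Gamma_u$, and put $\mathsf g=\int_0^{T_1}e^{-\nu s/N}(e^{-sY_0})^*\mathsf g_0\,ds$ with $T_1$ large. Then $\mathcal L_{Y_0}\mathsf g>-\frac\nu N\mathsf g$ over $\Gamma$, and hence on $\Gamma_u$ once $\delta_1$ is small.

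Now differentiate the equation covariantly. As long as $\|\psi\|_{C^1}$ is small, we get for $j\le N-2$
\[
(\partial_t+Y)|\nabla^j\psi|\le-\tfrac\nu4|\nabla^j\psi|+C_j(\epsilon+\|\psi\|_{C^{j-1}}),
\]
where the last norm is absent for $j=0$. Integration along characteristics, a continuity argument and induction on $j$ give a global solution with $\|\psi(t)\|_{C^{N-2}}\lesssim\epsilon$. Put $\phi=p_0(\phi_u-\psi)$. Then $\dot\phi+c_u\phi$ is $O(\epsilon)$ and vanishes where $\phi=0$, so it can be divided by $\phi$.
\end{proof}

\subsection{Reduction to unitary half-wave equations}

\begin{lemma}\label{l:half}
There are operators $T_\pm\in\Op S^{-1/2,0}$ and $B_\pm\in\Op S^{1/2,0}$, and Hermitian matrix symbols $b_\pm\in S^{0,-1-\sigma}$, with the following property. Put $P_\pm=\Op(-\beta\cdot\xi\pm\omega+b_\pm)$. If $\Psi$ solves \eqref{sys} on $\R^3$, then $v_\pm=T_\pm\Psi$ satisfy
\begin{align}
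(\partial_t+iP_\pm)v_\pm&\in T_\pm(f-\beta\rho)+\Op S^{-3/2,-1-\sigma}\,\Psi,\label{hw}\\
\Psi&\in B_+v_++B_-v_-+\Op S^{-1,0}(\rho,\Psi).\label{recon}
\end{align}
The principal symbol of $T_\pm$ is $\omega^{-1/2}\pi_\pm\G^{1/2}$, where $\pi_\pm$ are the eigenprojections of the symbol of $\mathcal A$ for the eigenvalues $-\beta\cdot\xi\pm\omega$.
\end{lemma}

\begin{proof}
The two signs are alike, so we take $+$ and write $\pi=\pi_+$. Write $\mathcal A=\Op(a+a_0)$, with $a$ the principal symbol and $a_0\in S^{0,-1-\sigma}$ Hermitian.

The number $\omega$ is a simple eigenvalue of $(i\xi\times)\G$. So a variation $\delta\G$ changes it according to $\delta\omega\,\pi=\omega\,\pi\G^{-1/2}(\delta\G)\G^{-1/2}\pi$. As $\omega$ is invariantly defined, the variation $(\partial_t-\mathcal L_\beta)\G$ gives $\delta\omega=\partial_t\omega-\{\beta\cdot\xi,\omega\}=\dot\omega$. Therefore
\begin{equation}\label{photon}
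\pi\mathsf K\pi=(\dot\omega/\omega)\pi .
\end{equation}
Let $\mathsf t=\omega^{-1/2}\pi$, and let $\mathsf t_1\in S^{-3/2,-1-\sigma}$ be a correction to be chosen. Modulo $\Op S^{-3/2,-1-\sigma}$, the operator
\[
(\partial_t+i\Op(p+b))\Op(\mathsf t+\mathsf t_1)-\Op(\mathsf t+\mathsf t_1)(\partial_t+i\mathcal A-\tfrac12\mathsf K)
\]
has symbol $\mathsf e+ib\mathsf t+i\mathsf t_1(p-a)$, where
\[
\mathsf e=\partial_t\mathsf t+\tfrac12\{p,\mathsf t\}-\tfrac12\{\mathsf t,a\}-i\mathsf ta_0+\tfrac12\mathsf t\mathsf K\in S^{-1/2,-1-\sigma}.
\]
Since $\pi(\partial\pi)\pi=0$ and $\pi(\partial a)\pi=(\partial p)\pi$, identity \eqref{photon} cancels the terms containing derivatives of $\omega^{-1/2}$. We are left with
\[
\pi\mathsf e\pi=-\omega^{-1/2}\pi(\tfrac12\{\pi,a\}+ia_0)\pi .
\]
This matrix is skew-Hermitian. Indeed, with $a'=a-p$ we have $a'\pi=0$, and so
\[
\pi\{\pi,a\}\pi=-\pi(\partial_\xi\pi\,a'\,\partial_x\pi-\partial_x\pi\,a'\,\partial_\xi\pi)\pi .
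\]
Hence there is a Hermitian $b$ with $ib\mathsf t=-\mathsf e\pi$. As $p-a$ is invertible on the range of $1-\pi$, we can also solve $i\mathsf t_1(p-a)=-\mathsf e(1-\pi)$. This proves \eqref{hw} with $T_+=\Op(\mathsf t+\mathsf t_1)\G^{1/2}$.

The third eigenspace of $a$ is spanned by $\G^{-1/2}\xi$. The corresponding component of $\G^{1/2}\Psi$ is determined to leading order by $\dv\Psi=\rho$, which gives \eqref{recon}.
\end{proof}

The complex conjugate of $v_-$ solves an equation of the same form as $v_+$. So it suffices to study
\begin{equation}\label{model}
(\partial_t+iP)v=h,\qquad P=\Op(p+b)=P^*,
\end{equation}
whose propagator $U(t,s)$ is unitary.

Given $\zeta\prec\zeta'$, fix cutoffs $\zeta\prec\zeta_2\prec\zeta_1\prec\zeta'$, and apply Lemma \ref{l:half} to $\zeta_1\Psi$. Call a function $\varpi(\lambda)$ of $\lambda=\jx$ \emph{admissible} if $\frac14\le\lambda\varpi'/\varpi\le s_0+1$ and $|(\lambda\partial_\lambda)^j\varpi|\lesssim\varpi$. Put $\varpi^-=\varpi\jx^{-1/2}$ and
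\[
\cE_\varpi=\|\varpi(D)v(T_0)\|+\|\zeta_2h\|^*_\varpi+\|h\|^*_{\varpi^-}+\|v\|_{\varpi^-}.
\]
The extra sources created by $\zeta_1$ are supported away from $\supp\zeta_2$. Hence
\begin{equation}\label{translate}
\cE_\varpi\lesssim\|\varpi^-(D)\zeta_1\Psi(T_0)\|+\|\zeta_1(f,\rho)\|^*_{\varpi^-}+\|\zeta'\Psi\|_{\varpi^-\jx^{-1/2}}.
\end{equation}

\section{High Frequency Estimates Part I: Away from the Trapped Set}\label{s:away}

\begin{proposition}\label{p:prop}
Let $a,e\in S^{0,0}$ be scalar symbols, independent of $t$ and homogeneous of degree zero. Assume that $e$ has compact support in $x$. Assume that $a$ is supported in the interior of $\{\zeta_2=1\}$, and equals either $0$ or $1$ for large $r$. Suppose that every backward $g_0$-orbit from $\supp a$ which converges to $\Gamma$ meets $\{e\ne0\}$. Then for small $\epsilon$ and admissible $\varpi$, solutions of \eqref{model} obey
\begin{equation}\label{prop}
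\|\Op(a)v\|_\varpi\lesssim\cE_\varpi+\|\Op(e)v\|_\varpi .
\end{equation}
\end{proposition}

\begin{proof}
\step{1}{The multiplier method} Let $m\ge0$ be a scalar symbol of size $\varpi^2$, supported in the interior of $\{\zeta_2=1\}$. Suppose that, for some symbols $a,e$ and modulo symbols of size $\mu(\varpi^-)^2$,
\begin{equation}\label{escape}
\dot m+c\mu m\le\mu\varpi^2(Ce^2-a^2).
\end{equation}
We claim that \eqref{prop} holds for these $a,e$. By sharp G\aa rding, the quantity
\[
\la\Op(m)v,v\ra+C\|\la x\ra^{-1/2}\varpi^-(D)v\|^2
\]
is non-negative. Its time derivative is $\la\Op(\dot m)v,v\ra+2\mathrm{Re}\la\Op(m)v,\zeta_2h\ra$, plus terms whose integral is $O(\cE_\varpi^2)$. Here we use that $b$ is Hermitian and $m$ is scalar. Since $m^2\lesssim\varpi^2m$, the source term is absorbed by $c\mu m$, at the cost of $(\|\zeta_2h\|^*_\varpi)^2$. Sharp G\aa rding applied to \eqref{escape} proves the claim. Its errors carry the weight $\la x\ra^{-2}\lesssim\mu$.

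\step{2}{The horizon} Take $m=\varpi(\xi_r)^2\chi(G)$, where $\chi$ is non-increasing, equals $1$ near $0$, and has small support. For small $\epsilon$, Lemma \ref{l:flow}ii) gives $\dot G>0$ on $\supp\chi'(G)$. As $\lambda\varpi'\ge\varpi/4$, it follows that $\dot m\le-cm$. This controls a neighborhood of $\mathcal R$ with $e=0$.

\step{3}{Incoming waves at infinity} For large $r$ we have
\[
\dot r=\mathsf y+O(r^{-1}),\qquad\dot{\mathsf y}=(1-\mathsf y^2)/r+O(r^{-1-\sigma}),\qquad\dot\varpi=O(r^{-1-\sigma})\varpi .
\]
Also $r^{-1-\sigma}\ll\mu\lesssim r^{-1}$. Let $M(r)=1+\int_0^r\mu$. Let $\chi_R$ increase from $0$ to $1$ on $[R,2R]$, and let $\chi_-$ decrease from $1$ to $0$ on $[-\frac12,-\frac14]$. For large $R$, the symbol $m=\varpi^2\chi_R(r)\chi_-(\mathsf y)e^{M(r)}$ has $\dot m\le-c\mu m$. This controls $\{r>2R,\ \mathsf y<-\frac12\}$ with $e=0$.

\step{4}{Propagation} Let $a$ have compact support in $x$. By Lemma \ref{l:flow}iii), the backward $g_0$-orbit of each point of $\supp a$ reaches $\{e\neq0\}$, or one of the two regions above, after a finite time $T_1$. After a partition of unity, the same is true on all of $\supp a$ for the flow of $g$, from any starting time, if $\epsilon$ is small. Put
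\[
m(t)=\int_0^{T_1}e^s(a^2\varpi^2)\circ\Phi_{t+s,t}\,ds,\qquad\text{so that}\qquad\dot m+m=e^{T_1}(a^2\varpi^2)\circ\Phi_{t+T_1,t}-a^2\varpi^2 .
\]
The first term on the right is supported in a region already under control. The support condition on $m$ holds because $r$ increases to the past inside the black hole. So Step 1 applies.

\step{5}{The rest of the far region} For large $r$, the derivative of $\mathsf yM(r)$ along the flow is at least $c\mu$. So $m=\varpi^2\chi_R(r)e^{-\mathsf yM(r)}$ satisfies $\dot m\le-c\mu m$ outside $R\le r\le2R$. If $a=1$ for large $r$, that annulus is covered by Step 4.
\end{proof}

\section{High Frequency Estimates Part II: The Trapped Set}\label{s:trap}

We compare $U$ with a propagator which periodically discards everything outside a small neighborhood of $\Gamma$. Fix $\tau$ with $e^{\nu\tau/2}\ge4$, and let $\delta\ll\delta_1$ be chosen below. Let $\chi=\cos\Theta$ and $\tilde\chi=\sin\Theta$, where the symbol $\Theta$ vanishes on $\cB_\delta$ and equals $\pi/2$ outside $\cB_{2\delta}$. Put
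\[
\cX=\Op(\chi)\mathsf d,\qquad\mathsf d=(1+K\jD^{-1})^{-1/2}.
\]
We have $\Op(\chi)^2+\Op(\tilde\chi)^2\le1+C\jD^{-1}$. So for large $K$,
\begin{equation}\label{loss}
\mathcal L(u)^2:=\|u\|^2-\|\cX u\|^2\gtrsim\|\Op(\tilde\chi)\mathsf du\|^2+\|u\|_{H^{-1/2}}^2 .
\end{equation}
Given times $t_n=t_0+n\tau$, let $\cU(t,s)$ evolve by $U$ and apply $\cX$ at each $t_n\in(s,t]$. It is a contraction on $L^2$.

\subsection{Exponential decay with a small loss}

\begin{lemma}\label{l:decay}
There are $\delta,\nu_1>0$ such that, for small $\epsilon$ and admissible $\varpi$,
\begin{equation}\label{decay}
\|\varpi(D)\,\cU(t,s)u\|\lesssim e^{-\nu_1(t-s)}\|\varpi(D)\jD^{1/16}u\| .
\end{equation}
\end{lemma}

\begin{proof}
\step{1}{Decay from $H^1$ to $L^2$} Extend the function $\phi$ of Lemma \ref{l:graph} by a cutoff independent of $\delta$. Put $W=\Op(\phi(t_n))$ and $W_+=\Op(\phi(t_{n+1}))$. Write $u'=\cX u$ and $u_+=U(t_{n+1},t_n)u'$. In this step, constants $C$ do not depend on $\delta$.

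On a fixed neighborhood of $\Gamma$ we have $\phi(t_{n+1})\circ\Phi_{t_{n+1},t_n}=\mathsf a\,\phi(t_n)$ with $0<\mathsf a\le\frac13$. Modulo a smoothing operator applied to $u$, the function $u'$ is microlocalized in $\cB_{2\delta}$. So Egorov's theorem, G\aa rding's inequality and \eqref{loss} give
\[
\|W_+u_+\|\le\tfrac12\|Wu'\|+C\|u'\|+C_\delta\mathcal L(u).
\]
The term $\|u'\|$ is handled by the uncertainty principle. Since $\{\phi,\phi_s\}\ge c$ near $\Gamma$,
\[
\|u'\|^2\le C\|Wu'\|\,\|\Op(\phi_s)u'\|+C_\delta\mathcal L(u)^2,\qquad\|\Op(\phi_s)u'\|\le3\delta\|u'\|+C_\delta\mathcal L(u).
\]
Therefore $\|u'\|\le C\delta\|Wu'\|+C_\delta\mathcal L(u)$. Next, $\{\phi,\chi\}=-\tilde\chi\{\phi,\Theta\}$ and $[W,\mathsf d]$ has order $-1$. So \eqref{loss} gives $\|Wu'\|\le\|Wu\|+C_\delta\mathcal L(u)$. Fixing $\delta$ small, we obtain
\[
\|W_+u_+\|\le\tfrac23\|Wu\|+C_\delta\mathcal L(u),\qquad\|u_+\|^2=\|u\|^2-\mathcal L(u)^2,\qquad\|u\|\le C_\delta(\|Wu\|+\mathcal L(u)).
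\]
For large $K'$, the quantity $\|Wu\|^2+K'\|u\|^2$ thus decreases in each step by at least $\frac19(\|Wu\|^2+\mathcal L(u)^2)$. This is a fixed fraction of its value. Hence $\|\cU(t,s)\|_{H^1\to L^2}\lesssim e^{-\nu_0(t-s)}$, with $\nu_0>0$ independent of $\epsilon$.

\step{2}{Slow growth in Sobolev spaces} Let $\tilde p$ be a positive elliptic symbol which equals $p_0$ on $\cB_{\delta_1}$. It changes by a factor $1+O(\epsilon)$ along an orbit from $\supp\chi$ in one step. With $a_1=2s_0+4$ we get
\[
\|\Op(\tilde p^{a_1})u_+\|^2\le(1+C\epsilon)\|\Op(\tilde p^{a_1})u\|^2+C\|u\|_{H^{a_1-1/2}}^2 .
\]
Given $\epsilon'>0$, add a large multiple of the inequality $\|u_+\|^2\le\|u\|^2$ to absorb the last term. Then $\|\cU(t,s)\|_{H^a\to H^a}\lesssim e^{\epsilon'(t-s)}$ for small $\epsilon$ and $a=a_1$. By interpolation the same is true for $0\le a\le a_1$.

\step{3}{Interpolation} Take $\epsilon'=\nu_0/32$. Interpolating the two bounds gives $\|\cU(t,s)\|_{H^{a+1/16}\to H^a}\lesssim e^{-\nu_0(t-s)/32}$ for $0\le a\le s_0+2$. The cases $a=0$ and $a=s_0+2$ imply \eqref{decay}, by a Littlewood--Paley decomposition and Schur's test.
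\end{proof}

\subsection{The sharp weighted estimate}

We treat both theorems at once, taking $w=1$ under \eqref{raykappa} and $\kappa=0$ under \eqref{rayw}. Let $e$ be a symbol which vanishes on $\cB_{\delta/16}$ and equals $1$ outside $\cB_{\delta/8}$, and put $E=\Op(e)$. By \eqref{shadow}, a ray segment spends a bounded time in $\supp e$. So in both cases, after increasing $A$,
\begin{equation}\label{ray}
\omega(t_2)+\int_{t_1}^{t_2}(w^2+e^2)\,\omega\,dt\le Ae^{\kappa(t_2-t_1)}\omega(t_1).
\end{equation}

Let $\lambda_k=2^{2^k}$ and $L_k=\log\lambda_k$. Let $1=\sum_{k\ge0}S_k$ be a partition into Fourier multipliers which is bounded in $S^{0,0}$. Here $S_k$ is supported in $\lambda_k\le|\xi|\le2\lambda_{k+1}$, with no lower bound when $k=0$. Fix a small $\eta>0$. Let $w_k^0$ be the convolution of $w$ in $x$ with a non-negative approximate identity of frequency at most $\lambda_k^\eta$. The assumption on $\varsigma$ gives
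\[
|w-w_k^0|\le c_kL_k^{-1/2},\qquad\sum c_k^2<\infty .
\]
Define
\[
w_k=w_k^0+L_k^{-1/2}\approx w+L_k^{-1/2},\qquad\bw_ku=(w_ku,Eu),\qquad\|u\|_X^2=\sum_k\|\bw_kS_ku\|_{L^2L^2}^2 .
\]
The dual space $X^*$ consists of the sums $\sum S_k\bw_k^*h_k$ with $\sum\|h_k\|^2_{L^2L^2}<\infty$.

The seminorms of $w_k$ which we use are $O(\lambda_k^{C\eta})$. So for $B\in\Op S^{0,0}$, the commutators $[\bw_kS_k,B]$ and $[S_k,B]$ have norm $O(\lambda_k^{-1/4})$ from $H^{-1/2}$ to $L^2$. Since $w_k\ge L_k^{-1/2}$, the $X$ norm controls $L^2H^{-1/2}$. It follows that such operators $B$ are bounded on $X$ and $X^*$. Moreover
\begin{equation}\label{embed}
\|u\|_{L^2H^{-1/2}}+\|wu\|_{L^2L^2}+\|Eu\|_{L^2L^2}\lesssim\|u\|_X\lesssim\|u\|_{L^2L^2}.
\end{equation}
To bound $wu$ here, write it as $\sum w_k^0S_ku+\sum(w-w_k^0)S_ku$. The first sum is almost orthogonal, and the second is estimated by Cauchy--Schwarz in $k$. By duality, $X^*$ contains $L^2H^{1/2}$, $wL^2L^2$ and $EL^2L^2$.

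\begin{lemma}\label{l:sharp}
Let $u(t)=\cU(t,t_0)u_0+\int_{t_0}^t\cU(t,s)h(s)\,ds$. If \eqref{ray} is valid with $\kappa=0$, then
\[
\|\jD^{1/2}u\|_X\lesssim\|u_0\|_{H^{1/2}}+\|\jD^{1/2}h\|_{X^*}.
\]
If it is valid with $w=1$, and $\theta\ge C_0\kappa$, then $\|u\|_{L^2H^{1/2}}\lesssim\|u_0\|_{H^{1/2+\theta}}+\|h\|_{L^2H^{1/2+\theta}}$.
\end{lemma}

\begin{proof}
Write $\jD^{1/2}h=\sum S_k\bw_k^*h_k$. Let $u^k$ be the solution with data $S_ku_0$ and the $k$-th source. Put $\mathcal G_k=\|S_ku_0\|_{H^{1/2}}+\|h_k\|_{L^2L^2}$. It suffices to prove that
\begin{equation}\label{goal}
\|\jD^{1/2}u\|_X^2\lesssim\sum_k\lambda_k^{2C_0\kappa}\mathcal G_k^2 .
\end{equation}
Indeed, when $w=1$ we have $X=L^2L^2$, and we can take $h_k$ at frequencies $\gtrsim\lambda_k$.

\step{1}{One logarithmic time interval} Let $[t',t'']$ have length at most $\eta L_k$. Define $m$, homogeneous of degree one, by solving backward in time
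\[
m(t'')=\omega,\qquad\dot m=-(w_k^2+e^2)\,\omega,\qquad m(t_n^-)=\chi^2m(t_n^+).
\]
An orbit contributes to $m$ only as long as it lies in $\supp\chi$ at the times $t_n$. It is then a ray segment, apart from two end pieces of length at most $\tau$. Since $w_k^2\lesssim w^2+L_k^{-1}$, condition \eqref{ray} gives
\[
0\le m\lesssim A_k\,\omega,\qquad A_k=A\lambda_k^{\eta\kappa}.
\]
Derivatives of the flow grow at most exponentially in time. So the seminorms of $m$ in the standard class $S^1_{1,0}$ which we use are $O(\lambda_k^{C\eta})$.

Let $u$ be any solution with the $k$-th source, and follow $\la\Op(m)u,u\ra$ in time. The remainders from the commutator with $P$, from the jumps, and from sharp G\aa rding are all of order zero. Their total is $O(\lambda_k^{C\eta}\|u\|^2_{L^\infty L^2})$. For the source term, the bound on $m$ and sharp G\aa rding give
\[
\|\bw_kS_k\jD^{-1/2}\Op(m)u\|\lesssim A_k\|\bw_k\jD^{1/2}u\|+\lambda_k^{C\eta}\|u\| .
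\]
We conclude that, on $[t',t'']$,
\begin{equation}\label{window}
\|u(t'')\|_{H^{1/2}}+\|\bw_k\jD^{1/2}u\|_{L^2L^2}\lesssim A_k\big(\|u(t')\|_{H^{1/2}}+\|h_k\|_{L^2L^2}\big)+\lambda_k^{C\eta}\|u\|_{L^\infty L^2}.
\end{equation}

\step{2}{Summation in time} Divide the time axis into intervals $I_j$ of length $\eta L_k$. Let $u^{k,j}$ be the part of $u^k$ generated by the source in $I_j$, including the data when $j=0$. Let $\mathcal G_{k,j}$ be the corresponding norm. Since $\cU$ is a contraction,
\[
\|u^{k,j}\|_{L^\infty L^2}\lesssim L_k^{1/2}\lambda_k^{-1/2}\mathcal G_{k,j}.
\]
So the last term of \eqref{window} is $O(\mathcal G_{k,j})$ once $\eta$ is small.

Fix an integer $n_0>1+(\eta\nu_1)^{-1}$. For $0\le i\le n_0$, iterating \eqref{window} bounds $\|\bw_k\jD^{1/2}u^{k,j}\|_{L^2(I_{j+i})L^2}$ by $CA_k^{n_0+1}\mathcal G_{k,j}$. For $i>n_0$, estimate \eqref{decay} bounds it by $CL_k\lambda_k^{1/8-\eta\nu_1(i-1)}\mathcal G_{k,j}$. The latter factors are summable in $i$, uniformly in $k$. Young's inequality now gives, with $C_0\ge\eta(n_0+1)$,
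\begin{equation}\label{block}
\|\bw_k\jD^{1/2}u^k\|_{L^2L^2}\lesssim\lambda_k^{C_0\kappa}\mathcal G_k .
\end{equation}

\step{3}{Summation in frequency} Use \eqref{decay} with $\varpi=\jx^{1/2\pm1/8}$. For $j\ge k+4$ and $j\le k-4$ respectively, it gives
\[
\|S_ju^k\|_{L^2H^{1/2}}\lesssim\lambda_j^{-1/8}\lambda_{k+1}^{3/16}\mathcal G_k,\qquad\|S_ju^k\|_{L^2H^{1/2}}\lesssim\lambda_{j+1}^{1/8}\lambda_k^{-1/16}\mathcal G_k .
\]
Both are $O(\lambda_{\max(j,k)}^{-1/32}\mathcal G_k)$. For $|j-k|\le3$ we have $w_j\approx w_k$. Commuting $S_j$ with $\bw_k$ then reduces $\|\bw_jS_j\jD^{1/2}u^k\|_{L^2L^2}$ to \eqref{block}, with an error bounded by $\|u^k\|_{L^2L^2}\lesssim\mathcal G_k$. This proves \eqref{goal}.
\end{proof}

\subsection{Proof of Proposition \ref{p:high}}

Let $v$ solve \eqref{model}. Let $\chi_0$ be a symbol equal to $1$ on $\cB_{\delta/4}$ and supported in $\cB_{\delta/2}$.

\step{1}{The incoming waves} Consider the points outside $\cB_\delta$ whose forward $g_0$-orbit lies in $\cB_{2\delta}$ at time $\tau$, or meets $\cB_{\delta/2}$ by that time. Let $\mathcal K$ be the closure of this set. It is disjoint from $\{\phi_u=0\}$, because there $|\phi_s|$ increases, by a factor of at least $4$ in time $\tau$. Choose a symbol $a$ equal to $1$ near $\mathcal K$ and supported in $\cB_{\delta_1}\setminus(\cB_{\delta/2}\cup\{\phi_u=0\})$.

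Proposition \ref{p:prop}, with no error symbol, gives $\|\Op(a)v\|_\varpi\lesssim\cE_\varpi$. By averaging we can choose $t_0\in[T_0,T_0+\tau]$ so that $z_n=\Op(a)(1-\Op(\chi))v(t_n)$ satisfies
\begin{equation}\label{zn}
\sum_{t_n\le T}\big(\|\varpi(D)z_n\|^2+\|\mu^{1/2}\varpi^-(D)v(t_n)\|^2\big)\lesssim\cE_\varpi^2 .
\end{equation}
Duhamel's formula bounds $\Op(\chi_0)v$ on $[T_0,t_0]$, and also $\cX v(t_0)$, by $\cE_\varpi$ at the level $\varpi$.

\step{2}{Comparison with $\cU$} Let $\psi(s)$ increase from $0$ to $1$ on a short interval $[0,\tau']$, during which orbits from $\supp a$ stay outside $\cB_{\delta/4}$. On $[t_n,t_{n+1})$ define
\[
u(t)=U(t,t_n)\big(\cX v(t_n)+\psi(t-t_n)z_n\big)+\int_{t_n}^tU(t,s)\zeta_2h\,ds .
\]
Then
\[
v-u=U(t,t_n)\Big((1-\psi)z_n+\big[(1-\Op(a))(1-\Op(\chi))+\Op(\chi)(1-\mathsf d)\big]v(t_n)\Big)+\int_{t_n}^tU(t,s)(1-\zeta_2)h\,ds .
\]
Apply $\Op(\chi_0)$ to this identity, or apply $\cX$ at $t=t_{n+1}$. By Egorov's theorem and the choice of $a$, every term except the one containing $z_n$ then gains a derivative, with rapid decay in $x$. The term containing $z_n$ vanishes at $t_{n+1}$. Put $y_n=\cX(v-u)(t_n^-)=u(t_n)-\cX u(t_n^-)$. From \eqref{zn} we get
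\[
\|\Op(\chi_0)(v-u)\|_\varpi^2+\sum_n\|\varpi(D)\jD^{1/2}y_n\|^2\lesssim\cE_\varpi^2 .
\]
Furthermore, with $h'=\psi'(t-t_n)U(t,t_n)z_n$ on $[t_n,t_{n+1})$,
\begin{equation}\label{repr}
u(t)=\cU(t,t_0)\cX v(t_0)+\int_{t_0}^t\cU(t,s)(\zeta_2h+h')\,ds+\sum_{t_0<t_n\le t}\cU(t,t_n)y_n .
\end{equation}
By \eqref{zn}, $\|\varpi(D)h'\|_{L^2L^2}\lesssim\cE_\varpi$. The source $h'$ is microlocalized where $e=1$. So for $\varpi=\jx^{1/2}$ we also have $\|\jD^{1/2}h'\|_{X^*}\lesssim\cE_{1/2}$. By \eqref{decay}, the last sum in \eqref{repr} is always $O(\cE_\varpi)$ in $L^2L^2$ after applying $\varpi(D)$.

\step{3}{Parts a) and b)} Apply \eqref{decay} to \eqref{repr}, and then Proposition \ref{p:prop} to the pair $(\zeta,\chi_0)$. This gives $\|\zeta v\|_\varpi\lesssim\cE_{\varpi\jx^{1/16}}$, provided both weights are admissible. Take $\varpi=\jx^{1/2}\varpi_s$, which qualifies uniformly in $\Lambda$. Since $\varpi_s\jx^{1/16}\le C_\Lambda$, part a) follows from \eqref{recon} and \eqref{translate}. Using Lemma \ref{l:sharp} in place of \eqref{decay} gives $\|\zeta v\|_{1/2}\lesssim\cE_{1/2+\theta}$, and hence part b).

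\step{4}{Part c)} The operators of order zero are bounded on $X^*$. So \eqref{hw} and the dual of \eqref{embed} give $\|\jD^{1/2}\zeta_2h\|_{X^*}\lesssim\cN_w+\|\Psi\|_{-1/8}$. Lemma \ref{l:sharp} and \eqref{translate} now yield
\[
\|\jD^{1/2}\Op(\chi_0)v\|_X\lesssim\cN_w+\|\Psi\|_{-1/8}.
\]
By \eqref{embed}, this also bounds $\|\Op(e\chi_0)v\|_{1/2}$. A backward orbit from $\supp(1-\chi_0)$ which converges to $\Gamma$ must cross $\{e\chi_0\ne0\}$. So Proposition \ref{p:prop} bounds $\|\Op(\zeta(1-\chi_0))v\|_{1/2}$. Part c) follows from \eqref{recon} and \eqref{embed}. \qed

\section{Necessity of the Ray Conditions. Proofs of the Remaining Statements}\label{s:nec}

\begin{lemma}[Wave packets]\label{l:beam}
There are $C_1,c>0$ with the following property. For every ray segment and every $\lambda\ge e^{C_1(1+t_2-t_1)}$, there is a free chargeless field with compactly supported data such that, for $t_1\le t\le t_2$ and $|s|\le1$,
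\[
\|\Psi(t)\|_{H^s}\lesssim\lambda^se^{C(t-t_1)},\qquad\int_{|x-\gamma(t)|\le\lambda^{-c}}|\Psi(t)|^2dx\gtrsim\frac{\omega(t)}{\omega(t_1)} .
\]
The first bound refers to a solution on $\R^3$, which is then restricted to $\Sigma$.
\end{lemma}

\begin{proof}
Let the ray start at $(x_1,\xi_1)$ with $|\xi_1|=1$. Let $\mathbf e$ be a unit vector with $i\xi_1\times\G\mathbf e=\omega\mathbf e$ at that point. Solve \eqref{sys} on $\R^3$ with no sources and with data
\[
\Psi(t_1)=\lambda^{-1/4}\curl\big(e^{i\lambda x\cdot\xi_1}\varphi(\lambda^{1/2}(x-x_1))\,\G(t_1,x_1)\mathbf e\big),\qquad\varphi\in C_0^\infty .
\]
The solution is divergence free on $\R^3$, so it has no charges. The $H^s$ bounds are the energy estimates for \eqref{symm}.

Let $b_1$ be a cutoff of degree zero to the $\lambda^{-\eta}$-neighborhood of $(x_1,\xi_1)$. Put $B(t)=\Op\big((b_1\omega^{1/2})\circ\Phi_{t_1,t}\big)$. If $C_1$ is large, this symbol has seminorms $O(\lambda^{C\eta})$. It is supported within $\lambda^{-\eta/2}$ of the ray, on orbits whose frequency ratios are comparable to those of the ray.

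Let $v=T_+\Psi$. The commutator $[\partial_t+iP,B]$ has order $-\frac12$. So \eqref{hw}, unitarity and the $H^{-1}$ bound give
\[
\|B(t)v(t)\|=\|B(t_1)v(t_1)\|+O(\lambda^{C\eta-1})\approx1 .
\]
On the other hand, $B(t)T_+$ has order zero, and its principal symbol is $O\big((\omega(t_1)/\omega(t))^{1/2}\big)$. By sharp G\aa rding, with $c=\eta/4$,
\[
1\lesssim\big(\omega(t_1)/\omega(t)\big)^{1/2}\|\Psi(t)\|_{L^2(|x-\gamma(t)|\le\lambda^{-c})}+\lambda^{C\eta-1/2}.
\]
The last term is negligible for small $\eta$ and large $C_1$.
\end{proof}

\begin{proof}[Proof of the converse statements in Theorems \ref{thmA} and \ref{thmB}]
Insert the field of Lemma \ref{l:beam} into \eqref{LEtheta} on $[t_1,t_2]$, with $\lambda=e^{C_1(1+t_2-t_1)}$. This gives $\omega(t_2)/\omega(t_1)\lesssim\lambda^{2\theta}$, which is \eqref{raykappa} with $\kappa=2C_1\theta$. Inserting it into \eqref{LEw} and letting $\lambda\to\infty$ gives \eqref{rayw}. Here only the continuity of $w$ in $x$ is used.
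\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part a) follows from \eqref{shift}. In parts b) and c), \eqref{shift} shows that $\omega$ is comparable to a constant on each segment. So \eqref{rayw} asks for a uniform bound on $\int w^2dt$. In part b) this follows from \eqref{shadow}.

In part c), suppose first that the integral converges. Put $\tilde{\mathsf w}(d)=\frac1{\log2}\int_d^{2d}\mathsf w(s)\frac{ds}s$. Then $\mathsf w(d)\le\tilde{\mathsf w}(d)\le\mathsf w(2d)$ and $|\tilde{\mathsf w}'(d)|\lesssim1/d$. So $\tilde{\mathsf w}$ defines a weight, with $\varsigma(d)\lesssim\mathsf w(4\sqrt d)+\sqrt d$. By \eqref{shadow} with $\epsilon=0$, its integral along any segment is at most $C\int_0^\infty\mathsf w(Ce^{-\nu t})^2dt<\infty$. Thus \eqref{LEw} holds for $\tilde{\mathsf w}$, and hence for $\mathsf w$.

Conversely, take a trapped orbit on which $r$ is maximal. By \eqref{radial}, there is a ray which approaches it from larger $r$, with $\dist(\gamma(t),\mathcal T)\ge ce^{-Ct}$. So \eqref{rayw} forces $\int_0^\infty\mathsf w(ce^{-Ct})^2dt<\infty$, which is the stated condition.
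\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\gamma$ be a circular equatorial null geodesic of $g_0$. It is an orbit of a Killing field $Z=\partial_t+\Omega\partial_\varphi$, and $d\,g_0(Z,Z)=0$ along $\gamma$. The covector $Z^\flat$ annihilates $Z$ on $\gamma$. So there is a smooth $Z$-invariant function $\mathsf a$, supported in $\cS$, with $\mathsf a=0$ and $d\mathsf a=Z^\flat$ along $\gamma$. For a small fixed $c_1>0$, the metric
\[
g=g_0+2c_1\epsilon\,\mathsf a\,dt^2
\]
is an $\epsilon$-perturbation. It agrees with $g_0$ on $\gamma$, and $Z$ is still Killing. Hence, along $\gamma$,
\[
\nabla_ZZ=-\tfrac12\nabla g(Z,Z)=-c_1\epsilon Z .
\]
So $\gamma$ is a null geodesic of $g$ with frequency $\omega(t)=e^{c_1\epsilon t}$. By Theorem \ref{thmA}b), estimate \eqref{LEtheta} fails for $\theta<c_1\epsilon/C_0$. By Lemma \ref{l:beam}, there is no uniform energy bound.

For \eqref{STest}, use Lemma \ref{l:beam} on $[0,T]$ with $\lambda=e^{C_1(1+T)}$. This field has $\overline F=0$ and $\|\Psi(0)\|\lesssim1$. Let $\chi$ be a spatial cutoff equal to $1$ near $\cS$, and let $t\in[T-1,T]$. For every small $s>0$,
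\[
\|\chi\Psi(t)\|^2\le\|w_{ln}^{-1}\chi\Psi\|\,\|w_{ln}\chi\Psi\|\lesssim\|w_{ln}^{-1}\chi\Psi\|\,\|\chi\Psi\|^{1-s}\|\chi\Psi\|_{H^1}^s .
\]
Therefore $\|w_{ln}^{-1}\chi\Psi(t)\|\gtrsim e^{(c_1\epsilon/2-Cs)T}$. For $s\ll\epsilon$ this is unbounded as $T\to\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} L. Andersson, P. Blue, \emph{Uniform energy bound and asymptotics for the Maxwell field on a slowly rotating Kerr black hole exterior}, J. Hyperbolic Differ. Equ. 12 (2015).
\bibitem{BT} G. Benomio, R. Teixeira da Costa, \emph{The Maxwell equations on full sub-extremal and extremal Kerr spacetimes}, arXiv:2512.08917.
\bibitem{Bl} P. Blue, \emph{Decay of the Maxwell field on the Schwarzschild manifold}, J. Hyperbolic Differ. Equ. 5 (2008).
\bibitem{Bu} N. Burq, \emph{Smoothing effect for Schr\"odinger boundary value problems}, Duke Math. J. 123 (2004).
\bibitem{Ch} S. Chandrasekhar, \emph{The Mathematical Theory of Black Holes}, Oxford University Press, 1983.
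\bibitem{DR} M. Dafermos, I. Rodnianski, \emph{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{Dy1} S. Dyatlov, \emph{Asymptotics of linear waves and resonances with applications to black holes}, Comm. Math. Phys. 335 (2015); arXiv:1305.1723.
\bibitem{Dy2} S. Dyatlov, \emph{Spectral gaps for normally hyperbolic trapping}, Ann. Inst. Fourier 66 (2016).
\bibitem{Ga} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}, 2nd ed., Springer, 2011, Chapter III.
\bibitem{Hi1} P. Hintz, \emph{Normally hyperbolic trapping on asymptotically stationary spacetimes}, arXiv:1811.07843.
\bibitem{Hi2} P. Hintz, \emph{(Non-)Linear waves on asymptotically flat spacetimes. II: trapping, bound states, nonlinear applications}, arXiv:2606.28008.
\bibitem{HK} G. Holzegel, C. Kauffman, \emph{A note on the wave equation on black hole spacetimes with small non-decaying first order terms}, arXiv:2005.13644.
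\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{Ji} Q. Jia, \emph{Propagation of singularity with normally hyperbolic trapping}, arXiv:2206.04820.
\bibitem{LT} H. Lindblad, M. Tohaneanu, \emph{A local energy estimate for wave equations on metrics asymptotically close to Kerr}, arXiv:2004.05664.
\bibitem{Ma} S. Ma, \emph{Uniform energy bound and Morawetz estimate for extreme components of spin fields in the exterior of a slowly rotating Kerr black hole I: Maxwell field}, arXiv:1705.06621.
\bibitem{MS1} S. Ma, J. Szeftel, \emph{Energy-Morawetz estimates for the wave equation in perturbations of Kerr}, arXiv:2410.02341.
\bibitem{MS2} S. Ma, J. Szeftel, \emph{Energy-Morawetz estimates for Teukolsky equations in perturbations of Kerr}, arXiv:2603.23437.
\bibitem{MMTT} J. Marzuola, J. Metcalfe, D. Tataru, M. Tohaneanu, \emph{Strichartz estimates on Schwarzschild black hole backgrounds}, Comm. Math. Phys. 293 (2010).
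\bibitem{MST} J. Metcalfe, J. Sterbenz, D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, Amer. J. Math. 142 (2020).
\bibitem{MTT} J. Metcalfe, D. Tataru, M. Tohaneanu, \emph{Pointwise decay for the Maxwell field on black hole space-times}, Adv. Math. 316 (2017).
\bibitem{Mi} P. Millet, \emph{Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$}, arXiv:2302.06946.
\bibitem{NZ} S. Nonnenmacher, M. Zworski, \emph{Decay of correlations for normally hyperbolic trapping}, Invent. Math. 200 (2015).
\bibitem{Sb} J. Sbierski, \emph{Characterisation of the energy of Gaussian beams on Lorentzian manifolds}, Anal. PDE 8 (2015).
\bibitem{SRT} Y. Shlapentokh-Rothman, R. Teixeira da Costa, \emph{Boundedness and decay for the Teukolsky equation on Kerr in the full subextremal range $|a|<M$}, arXiv:2007.07211 and arXiv:2302.08916.
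\bibitem{ST} J. Sterbenz, D. Tataru, \emph{Local energy decay for Maxwell fields part I: Spherically symmetric black-hole backgrounds}, Int. Math. Res. Not. (2015); arXiv:1305.5261.
\bibitem{Ta} M. Taylor, \emph{Pseudodifferential Operators}, Princeton University Press, 1981.
\bibitem{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).
\bibitem{WZ} J. Wunsch, M. Zworski, \emph{Resolvent estimates for normally hyperbolic trapped sets}, Ann. Henri Poincar\'e 12 (2011).
\end{thebibliography}
\end{document}
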